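\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,esint,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

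\title[On the derivation of a Vlasov--Darcy system]{On the derivation of a Vlasov--Darcy system from a random cloud of inertial spheres in a Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ spheres of radius $r$ that move by Newton's laws in a periodic Stokes flow, with no-slip conditions and a Stokes number of order one. Two spheres coalesce when their gap falls to a fixed, arbitrarily small fraction of their radii. The initial positions and velocities are drawn independently from a smooth phase-space density. For $N^{-1}\ll r\ll N^{-7/9}$ we prove quantitative convergence to a Vlasov equation coupled with Darcy's law, on the whole lifespan of its smooth solution. The same estimate covers the critical radius $r\sim 1/N$, where the limit is the Vlasov--Stokes system and the time interval is arbitrary.
\end{abstract}

\maketitle
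\tableofcontents

\section{Introduction}

A thin spray is usually described by a kinetic equation for the droplets, coupled through a friction force to an equation for the gas \cite{ORourke,Williams}. This paper derives such a description from the motion of individual spheres, in a regime where the cloud screens the viscous stresses. When the inertia of the gas is neglected, the model reads
\begin{equation}\label{eq:limit}
\left\{
\begin{aligned}
&\partial_t f+v\cdot\nabla_x f+\dv_v\big[(g+u-v)f\big]=0,\\
&-\nu\Delta u+\nabla p=j-\rho u,\qquad \dv u=0,
\end{aligned}\right.
\qquad \rho=\int f\dd v,\quad j=\int vf\dd v .
\end{equation}
Here $f(t,x,v)$ is the distribution of the droplets, $(u,p)$ are the velocity and pressure of the gas, and $g\in\R^3$ is the gravity. For $\nu>0$ this is the Vlasov--Stokes system. For $\nu=0$ the gas obeys Darcy's law in a porous medium made of the moving droplets, and we call \eqref{eq:limit} the \emph{Vlasov--Darcy system}.

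The formal argument behind \eqref{eq:limit} is as follows. By Stokes' law, a sphere of radius $r$ and velocity $V$ exerts the force $6\pi r(V-u)$ on a fluid of unit viscosity. Adding these forces for $N$ spheres in a unit box gives the fluid equation, with $\nu=1/\gamma$ and
\[
\gamma=6\pi Nr .
\]
In terms of the volume fraction $\varphi$ one has $\gamma=9\varphi/(2r^2)$. This number is often large even for a very dilute cloud: it exceeds $10^4$ when $\varphi=r=10^{-4}$. Kinetic theories of gas--solid suspensions such as \cite{Koch} concern clouds with large $\gamma$.

When the positions and velocities of the spheres are prescribed, the fluid equation is well understood. For periodic obstacles, Allaire \cite{Allaire} obtained Brinkman's law if $\gamma\sim1$ and Darcy's law if $\gamma\to\infty$. Nonzero velocities were included in \cite{DGR,Hil}, and Giunti \cite{Giunti} proved Darcy's law for random obstacles at rest. Carrapatoso and Hillairet \cite{CH} treated random positions and velocities with a chaotic law, for $r=1/N$. They proposed this as a step towards the time-dependent problem, where one must show that the dynamics keeps the cloud in configurations for which the fluid equation is valid. That question is our starting point.

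Less is known about the dynamics. Spheres without inertia were studied in \cite{JO,Hofer,Mecherbet}. H\"ofer and Schubert \cite{HS1,HS2} allowed an inertia that vanishes in the limit. H\"ofer, Mecherbet and Schubert \cite{HMS} reached a fixed inertia for monokinetic data and short times. These three papers on inertial spheres assume $\gamma\sim1$, and they propagate a lower bound on the distances between particles. In other derivations, such as \cite{FLR,GOPR}, a smoothed drag is postulated at the microscopic level. To our knowledge, no derivation is available at fixed inertia when $\gamma\to\infty$.

Two difficulties appear in that regime. First, the limit $\nu\to0$ is singular: $u$ is no smoother than $\rho$ and $j$, and a thin empty channel can change the whole flow (Remark~\ref{rem:channel}). Second, for kinetic data one expects about $N^2r^2\sim\gamma^2$ near contacts per unit time, so that distances cannot be controlled.

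\medskip

We now describe the particle system. Let $\T=\R^3/\mathbb Z^3$ and fix $\delta\in(0,1]$. The cloud consists of $N$ \emph{droplets} of radius $r$ and unit mass. At each time they are grouped into \emph{drops}, which are the blocks $a$ of a partition $\cP$ of $\{1,\dots,N\}$. The drop $a$ has mass $m_a=\#a$, radius $r_a=m_a^{1/3}r$ and state $Z_a=(X_a,V_a)\in\T\times\R^3$. It occupies the ball $B_a=B(X_a,r_a)$. We identify the block $\{i\}$ with $i$. A configuration $(\cP,\mathbf Z)$ is \emph{admissible} if
\begin{equation}\label{eq:adm}
|X_a-X_b|>\ell_{ab}:=(1+\delta)(r_a+r_b)\qquad\text{for all }a\ne b .
\end{equation}
In an admissible configuration, the velocity $U$ of the gas solves
\begin{equation}\label{eq:stokes}
\left\{
\begin{aligned}
&-\Delta U+\nabla P=0,\quad\dv U=0&&\text{in }\T\setminus\textstyle\bigcup_a\overline{B_a},\\
&U=V_a+\Omega_a\times(x-X_a)&&\text{in }\overline{B_a},
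\end{aligned}\right.
\qquad\qquad\int_\T U=0 .
\end{equation}
The pressure $P$ is the sum of a periodic function and a linear one, whose slope is the multiplier of the zero-flux condition. The angular velocities $\Omega_a$ are such that the hydrodynamic torques vanish. With $n$ the outer normal to $B_a$, the drops obey
\begin{equation}\label{eq:newton}
\dot X_a=V_a,\qquad m_a\dot V_a=m_ag-F_a,\qquad
F_a=-\frac1{6\pi r}\int_{\partial B_a}\big(\nabla U+\nabla U^\top-P\,\mathbb I\big)n\dd S .
\end{equation}
The normalization gives an isolated droplet the relaxation time $1$.

Whenever \eqref{eq:adm} fails for a pair $\{a,b\}$, the two drops \emph{coalesce}. They are replaced by the drop $a\cup b$, placed at their center of mass and carrying their total momentum. If several pairs violate \eqref{eq:adm}, we order the blocks by their least elements, merge the lexicographically first pair, and repeat until the configuration is admissible. This rule represents the rupture of the gas film between two droplets. We start from the partition into singletons, with arbitrary states $\mathbf Z^0=(Z_1^0,\dots,Z_N^0)$, and apply the rule at time $0$ as well. The resulting dynamics is deterministic and global in time (Section~\ref{sec:resistance}).

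\subsection{Main result}
We consider \eqref{eq:limit} on $\T$ with the same conventions, $\int_\T u=0$ and $p$ periodic up to a linear function. We write $\la v\ra=(1+|v|^2)^{1/2}$.

\begin{assumption}\label{ass}
The initial datum $f_0$ is a positive $C^4$ probability density on $\T\times\R^3$. For some $C_0>0$,
\[
|\nabla_{x,v}\log f_0|\le C_0\la v\ra,\qquad
|\partial_{x,v}^\alpha f_0|\le C_0\,e^{-|v|^2/C_0}\quad\text{for }|\alpha|\le4 .
\]
\end{assumption}

Examples are the finite mixtures of Maxwellians with smooth positive densities, smooth mean velocities and constant temperatures. The following statement is proved in Appendix~\ref{app:limit}.

\begin{proposition}\label{prop:limit}
Under Assumption~\ref{ass}, for each $\nu\ge0$ the system \eqref{eq:limit} has a unique maximal solution with $f\in C^1$ and
$u\in L^\infty_{\rm loc}([0,T_*);H^4)\cap C([0,T_*);C^2)$. One has $T_*>0$, and $T_*=\infty$ if $\nu>0$. For each $T<T_*$ there are $C_1\ge1$ and $\beta>0$ such that, on $[0,T]$,
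\begin{equation}\label{eq:bounds}
0<f\le C_1e^{-\beta|v|^2},\qquad|\nabla_v\log f|\le C_1\la v\ra,\qquad\rho\ge1/C_1 .
\end{equation}
\end{proposition}

Let $\bar Z_i=(\bar X_i,\bar V_i)$ be the characteristic of \eqref{eq:limit} issued from $Z_i^0$:
\[
\dot{\bar X}_i=\bar V_i,\qquad\dot{\bar V}_i=g+u(t,\bar X_i)-\bar V_i,\qquad \bar Z_i(0)=Z_i^0 .
\]
Let $S_T$ be the set of droplets that do not coalesce during $[0,T]$.

\begin{theorem}\label{thm:main}
Let $f_0$ satisfy Assumption~\ref{ass}, let $\nu\ge0$ and $0<T<T_*$. There are $c,C>0$, depending only on $f_0,\nu,T,g,\delta$, with the following property. Suppose that $N$, $r$ and $\sigma$ satisfy
\begin{equation}\label{eq:window}
(Nr^3)^{1/4}+(\gamma^{-1}-\nu)^2\ \le\ \sigma\ \le\ c\,(1+\gamma)^{-3/2},
\end{equation}
and that $\mathbf Z^0$ has a density $f_0^N\le e^{N\sigma}f_0^{\otimes N}$. Then, with probability at least $1-Ce^{-N\sigma}$,
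\begin{equation}\label{eq:main}
\frac{N-\#S_T}{N}+\frac1N\sum_{i\in S_T}\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|^2\le C\sigma,
\qquad
\int_0^T\|U-u\|_{L^2(\T)}^2\dd t\le C\gamma\sigma .
\end{equation}
\end{theorem}

The theorem applies in particular to independent data, with no condition on the initial distances. We denote by $\mu^N_t=N^{-1}\sum_am_a\delta_{Z_a(t)}$ the empirical distribution of mass.

\begin{corollary}\label{cor:main}
Let the $Z_i^0$ be independent with law $f_0$ satisfying Assumption~\ref{ass}. Let $N\to\infty$ in one of the following regimes.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item \emph{Vlasov--Darcy:} $Nr\to\infty$ and $N^{7/9}r\to0$, with $\nu=0$ and $T<T_*$.
\item \emph{Vlasov--Stokes:} $6\pi Nr\to1/\nu\in(0,\infty)$, with $T<\infty$ arbitrary.
\end{enumerate}
Then $U\to u$ in $L^2((0,T)\times\T)$ in probability, and for large $N$
\[
\E\Big[\sup_{t\le T}\|\mu_t^N-f(t)\|_{[C_b^{0,1}]^*}\Big]\le C\Big(N^{-1/6}+(Nr^3)^{1/8}+|\gamma^{-1}-\nu|\Big)\longrightarrow0 .
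\]
\end{corollary}

\begin{remark}\label{rem:channel}
Chaoticity, under the uniform bounds of \cite{CH}, yields Brinkman's law. Darcy's law needs a quantitative condition. Let $f_0$ be a Maxwellian centered at $e_3$ and independent of $x$. Then $u(0)=0$, and the predicted total drag is $\sum_aF_a\cdot e_3\sim N$. Consider a configuration of kinetic energy $O(N)$ in which no drop meets a cylinder of radius $\ell$ parallel to $e_3$. Emptying this cylinder costs a relative entropy of order $N\ell^2$. Let $\zeta(x_1,x_2)$ be a bump of unit mass carried by its cross-section. The field $\phi=(1-\zeta)e_3$ is divergence-free, has zero mean, equals $e_3$ on the drops, and satisfies $\int|\nabla\phi|^2\lesssim\ell^{-4}$. By \eqref{eq:force} below and Lemma~\ref{lem:corr}(ii),
\[
\Big|\sum_aF_a\cdot e_3\Big|\lesssim N(\gamma\ell^4)^{-1/2}.
\]
For $\gamma^{-1/4}\ll\ell\ll1$ the drag is therefore lost, although the relative entropy is $o(N)$. The upper bound in \eqref{eq:window} excludes such channels. It requires $N\sigma$ to be smaller than the number of droplets in a cube whose side is the screening length $\gamma^{-1/2}$.
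\end{remark}

\begin{remark}
We expect the Vlasov--Darcy limit to hold for all $N^{-1}\ll r\ll N^{-1/2}$, the range in which a typical droplet meets no other one. We do not reach that range. The proof also uses the coalescence rule in an essential way, although \eqref{eq:main} shows that it affects a vanishing fraction of the cloud. Thus we do not treat spheres that interact by lubrication down to arbitrarily small gaps, and Theorem~\ref{thm:main} does not contain the results of \cite{HS2,HMS}. On the other hand, the proof is unchanged if rotations are suppressed, as they are in \cite{CH}.
\end{remark}

\subsection{Overview of the proof}
We use the relative entropy method of Yau \cite{Yau}, which Jabin and Wang \cite{JW} brought to Vlasov systems with bounded forces. Here it is run along each trajectory rather than in expectation, because our large deviation bound holds only below a threshold. There are four steps.

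\begin{itemize}
\item In Section~\ref{sec:random} we study independent droplets. The main result is an exponential bound for the error in the drag law, with constants independent of $\gamma$. We write this error as the value of a quadratic maximization problem and insert the droplets one at a time, which produces a supermartingale. The one-step update is familiar from on-line least squares \cite{AW}.

\item In Section~\ref{sec:dynamics} we prove a Liouville inequality that survives coalescence. The relative variables lost in each merger are integrated out, and all the mergers together cost a factor $e^{CN^2r^2}$.

\item In Section~\ref{sec:estimate} we bound the error in the forces, for every admissible configuration of bounded energy, by the quantities of Section~\ref{sec:random}.

\item In Section~\ref{sec:proof} we combine these results in a Gronwall argument.
\end{itemize}
Appendix~\ref{app:corr} contains the construction of the correctors, and Appendix~\ref{app:limit} the analysis of \eqref{eq:limit}.

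\subsection*{Notations}
We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $f_0,\nu,T,g,\delta$. Such constants never depend on $c$. We assume \eqref{eq:window} with $c\le1$ throughout, and we set
\[
d=(r/N)^{1/4},\qquad\eps=(Nr^3)^{1/4}=r/d=Nd^3 .
\]
From \eqref{eq:window} one gets
\begin{equation}\label{eq:scales}
\gamma^{-1}\le1+\nu,\qquad r\le N^{-7/9},\qquad N^{-1/2}+r+d^2+Nr^2\lesssim\eps\le\sigma\le c .
\end{equation}
By taking $c$ small, we may therefore assume that $N$ is large and that $\eps$, $d$, $N^2r^3$ and $\ell_{ab}$ are small.

Let $\cH$ be the space of divergence-free fields in $H^1(\T)$ with zero mean, endowed with
\[
(\phi,\phi')=\frac1{6\pi r}\int_\T\nabla\phi:\nabla\phi',\qquad\|\phi\|^2=(\phi,\phi).
\]
We write $\|\phi\|_B$ when the integral is restricted to $B$, and $\phi_d(x)=\fint_{B(x,d)}\phi$. The map $\phi\mapsto\phi_d$ is a symmetric contraction of $\cH$. The inequalities of Sobolev and H\"older give
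\begin{equation}\label{eq:sob}
\|\phi\|_{L^6}^2\lesssim r\|\phi\|^2,\qquad\|\phi_d\|_{L^\infty}^2\lesssim\eps\|\phi\|^2 .
\end{equation}
The fluid equation in \eqref{eq:limit} means that
\begin{equation}\label{eq:weak}
\nu\int_\T\nabla u:\nabla\phi=\int_\T(j-\rho u)\cdot\phi\qquad\text{for all }\phi\in\cH .
\end{equation}

\section{Properties of random configurations}\label{sec:random}

We fix $t\in[0,T]$ and omit it from the notation. Let $z_k=(x_k,v_k)$, $1\le k\le n$, be independent with law $f$, where $n\le N$. Let $\cO\subset\T$ be a deterministic Borel set with $|\cO|\lesssim\eps$. It will later represent the region obstructed by the coalesced drops. We put
\[
\cO_k=\cO\cup\bigcup_{l<k}\overline B(x_l,2d),\qquad\theta_k=\mathbf 1_{x_k\notin\cO_k}.
\]
Then $|\cO_k|\lesssim\eps$, and the balls $B(x_k,d)$ with $\theta_k=1$ are disjoint. We call $k$ \emph{isolated} if $x_k\notin\cO$ and $|x_k-x_l|>2d$ for all $l\ne k$, and \emph{crowded} otherwise. An isolated index has $\theta_k=1$.

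By \eqref{eq:bounds}, the conditional density of $v_k$ given $x_k$ is at most $C_1^2e^{-\beta|v|^2}$.

\subsection{Estimating the weight of crowded droplets}

\begin{lemma}\label{lem:crowded}
For $0\le\eta\le\beta/2$ one has
$\E\exp\big(\eta\sum_{k\ \mathrm{crowded}}\la v_k\ra^2\big)\le e^{CN\eps}$.
\end{lemma}

\begin{proof}
Integrating the velocities first bounds the expectation by $\E\,C^{n_1}$, where $n_1$ is the number of crowded indices. Let $n_0=\#\{k:\theta_k=0\}$. If $k$ is crowded and $\theta_k=1$, there is $l>k$ with $|x_k-x_l|\le2d$, and then $\theta_l=0$. By a volume comparison, each $l$ arises from at most $27$ indices $k$. Hence $n_1\le28n_0$.

Given $z_1,\dots,z_{k-1}$, the probability that $\theta_k=0$ is $\int_{\cO_k}\rho\lesssim\eps$. Therefore $\E\,C^{28n_0}\le(1+C'\eps)^N$.
\end{proof}

\subsection{Estimating the fluctuations of the drag}
Let $h:\T\times\R^3\to\R^3$ be measurable with $|h|\lesssim\la v\ra$, and let $j_h=\int hf\dd v$. For $k\le n$ and $\phi\in\cH$, define
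\[
L_k(\phi)=\sum_{l\le k}\theta_l\,h(z_l)\cdot\phi_d(x_l)-k\int_\T j_h\cdot\phi_d,
\qquad
q_k(\phi)=\|\phi\|^2+\sum_{l\le k}\theta_l|\phi_d(x_l)|^2 .
\]
The quantity to be controlled is
\begin{equation}\label{eq:defD}
\cD[h]=\sup_{\phi\in\cH}\big(2L_n(\phi)-q_n(\phi)\big)=\sup_{\phi\ne0}\frac{L_n(\phi)^2}{q_n(\phi)} .
\end{equation}
The sum in $q_n$ expresses the screening by the droplets. It is what makes the next estimate uniform in $\gamma$.

\begin{proposition}\label{prop:fluct}
There are $\eta_0,C>0$ such that, for all $\eta\in[0,\eta_0]$ and $\Gamma>0$,
\[
\E\exp\big(\eta\min(\cD[h],\Gamma)\big)\le\exp\big(CN(\eps+(r\Gamma)^3)\big).
\]
\end{proposition}

\begin{proof}
Let $\cD_k=\sup(2L_k-q_k)$ and let $\phi^k$ be the maximizer. Then $\cD_0=0$, $\cD_n=\cD[h]$ and $\cD_k=q_k(\phi^k)$. Moreover,
\begin{equation}\label{eq:concave}
(2L_k-q_k)(\phi^k+\phi)=\cD_k-q_k(\phi)\le\cD_k-\|\phi\|^2 .
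\end{equation}
Fix $k\ge1$ and put $\omega=(\phi^{k-1})_d$. This field depends only on $z_1,\dots,z_{k-1}$. By \eqref{eq:sob},
\begin{equation}\label{eq:omega}
\|\omega\|_{L^6}^2\lesssim r\cD_{k-1}.
\end{equation}

\emph{Step 1: inserting one droplet.}
We evaluate $2L_k-q_k$ at $\phi^{k-1}+\phi$ and use \eqref{eq:concave} at rank $k-1$. The result is at most
\begin{multline*}
\cD_{k-1}+\theta_k\big(2h(z_k)\cdot\omega(x_k)-|\omega(x_k)|^2\big)-2\int j_h\cdot\omega\\
+C\big(\la v_k\ra+\theta_k|\omega(x_k)|\big)\|\phi_d\|_{L^\infty}-\|\phi\|^2 .
\end{multline*}
By \eqref{eq:sob}, the second line is at most $C\eps(\la v_k\ra^2+\theta_k|\omega(x_k)|^2)$. Since $\eps$ is small,
\[
\cD_k-\cD_{k-1}\le\theta_k\Big(2h(z_k)\cdot\omega(x_k)-\tfrac12|\omega(x_k)|^2\Big)-2\int j_h\cdot\omega+C\eps\la v_k\ra^2 .
\]

\emph{Step 2: integrating the velocity.}
Put $\bar h=j_h/\rho$, which is bounded. The Gaussian bound on the conditional law of $v_k$ gives, for all $\xi\in\R^3$ and $0\le s\le\beta/2$,
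\[
\E\big[e^{\xi\cdot(h(z_k)-\bar h(x_k))}\,\big|\,x_k\big]\le e^{C|\xi|^2},
\qquad
\E\big[e^{s\la v_k\ra^2}\,\big|\,x_k\big]\le e^{Cs}.
\]
We combine these bounds by the Cauchy--Schwarz inequality. For small $\eta$, the resulting term $C\eta^2\theta_k|\omega(x_k)|^2$ is at most $\frac\eta4\theta_k|\omega(x_k)|^2$. Hence
\begin{equation}\label{eq:step2}
\E\big[e^{\eta(\cD_k-\cD_{k-1})}\,\big|\,z_1,\dots,z_{k-1}\big]\le\exp\Big(C\eps-2\eta\int j_h\cdot\omega\Big)\int_\T\rho\,e^{\eta y}\dd x,
\end{equation}
where $y=\mathbf 1_{\T\setminus\cO_k}\big(2\bar h\cdot\omega-\frac14|\omega|^2\big)$.

\emph{Step 3: integrating the position.}
Let $K\ge1$ be a bound for $|\bar h|$, and let $\eta\le1/(64K^2)$. We claim that, pointwise on $\T$,
\begin{equation}\label{eq:pointwise}
e^{\eta y}\le1+2\eta\,\bar h\cdot\omega+C\big(\mathbf 1_{\cO_k}+|\omega|^6\big).
\end{equation}
On $\cO_k$ we have $y=0$, and \eqref{eq:pointwise} follows from $|\omega|\le1+|\omega|^6$. Where $|\omega|>8K$ we have $y\le0$ and $|\omega|\le|\omega|^6$, so it holds there too. At the remaining points $|y|\le4K|\omega|$ and $|\eta y|\le1/2$, whence
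\[
e^{\eta y}\le1+\eta y+\eta^2y^2\le1+2\eta\,\bar h\cdot\omega+\eta|\omega|^2\big(16K^2\eta-\tfrac14\big)\le1+2\eta\,\bar h\cdot\omega .
\]
This proves the claim. We integrate \eqref{eq:pointwise} against $\rho$ and use $1+s\le e^s$. The terms $2\eta\int j_h\cdot\omega$ then cancel in \eqref{eq:step2}. With \eqref{eq:omega} we obtain
\[
\E\big[e^{\eta(\cD_k-\cD_{k-1})}\,\big|\,z_1,\dots,z_{k-1}\big]\le\exp\big(C\eps+C(r\cD_{k-1})^3\big).
\]

Let $\tau$ be the first index with $\cD_\tau\ge\Gamma$, or $\tau=n$ if there is none. Then
$\exp\big(\eta\cD_{k\wedge\tau}-Ck(\eps+(r\Gamma)^3)\big)$ is a supermartingale. Since $\min(\cD_n,\Gamma)\le\cD_\tau$, the proposition follows.
\end{proof}

\section{Properties of the dynamics for fixed $N$}\label{sec:dynamics}

\subsection{The resistance matrix}\label{sec:resistance}
Consider an admissible configuration and a family of vectors $\mathbf k=(k_a)_{a\in\cP}$. Let $\cH[\mathbf k]$ be the set of $\phi\in\cH$ that coincide in each $B_a$ with a rigid motion of value $k_a$ at $X_a$. The weak solution $U$ of \eqref{eq:stokes} is the element of least norm in $\cH[\mathbf V]$. An integration by parts gives
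\begin{equation}\label{eq:force}
(U,\phi)=\sum_ak_a\cdot F_a\qquad\text{for all }\phi\in\cH[\mathbf k].
\end{equation}
Thus $\mathbf F=\mathcal R\mathbf V$, where the symmetric matrix $\mathcal R$ depends only on $\cP$ and the positions, and
\begin{equation}\label{eq:var}
\mathbf k\cdot\mathcal R\mathbf k=\min_{\phi\in\cH[\mathbf k]}\|\phi\|^2 .
\end{equation}

The matrix $\mathcal R$ is smooth as long as the closed balls are disjoint. Indeed, small displacements of the balls are realized by a smooth family of volume-preserving diffeomorphisms that are translations near each ball. Pulling vector fields back turns \eqref{eq:var} into the minimization, over a fixed affine space, of a coercive quadratic form with smooth coefficients.

It follows that, between mergers, \eqref{eq:newton} is a smooth differential equation. Its divergence in phase space is $-\cT$, where
\[
\cT=\sum_am_a^{-1}\operatorname{tr}\mathcal R_{aa}.
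\]
At a merger of $a$ and $b$,
\begin{equation}\label{eq:merge}
m_a|V_a|^2+m_b|V_b|^2=m_{a\cup b}|V_{a\cup b}|^2+\mu_{ab}|V_a-V_b|^2,\qquad\mu_{ab}=\frac{m_am_b}{m_a+m_b}\ge\frac12 .
\end{equation}
Since $\mathcal R\ge0$, the energy $\cE=\sum_am_a\la V_a\ra^2$ satisfies
\begin{equation}\label{eq:energy}
\cE(t)\le e^{|g|t}\sum_{i=1}^N\la V_i^0\ra^2 .
\end{equation}
There are at most $N-1$ mergers, so the dynamics is defined for all times and all initial states.

\subsection{A Liouville inequality with coalescence}
To a trajectory started at time $s$ we attach the weight
\[
J(s,t)=\exp\Big(-\int_s^t\cT\dd\tau-\beta\sum_{\text{mergers in }[s,t]}\mu_{ab}|V_a-V_b|^2\Big),
\]
where the velocities are taken just before each merger.

\begin{lemma}\label{lem:liouville}
For each $A\ge1$ there is $C_A$, depending only on $A,\beta,T$, such that the following holds if $C_AN^2r^3\le1$. Let $\Phi_\cP\ge0$ be Borel functions on $(\T\times\R^3)^\cP$ with
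$\int\Phi_\cP\dd\mathbf Z\le A^{N-\#\cP}M$ for every partition $\cP$. Then, for $t\le T$,
\[
\int_{(\T\times\R^3)^N}J(0,t)\,\Phi_{\cP(t)}(\mathbf Z(t))\dd\mathbf Z^0\le2M\,e^{C_AN^2r^2}.
\]
\end{lemma}

\begin{proof}
Fix $t$. For a partition $\cP$ and $s\le t$, let
\[
I(\cP,s)=\int_{(\T\times\R^3)^\cP}J(s,t)\,\Phi_{\cP(t)}(\mathbf Z(t))\dd\mathbf Z ,
\]
where the trajectory starts at time $s$ from $(\cP,\mathbf Z)$, admissible or not. Let $\cP_{ab}$ be the partition obtained by merging $a$ and $b$, and let $\mathbf Z'$ be the state just after this merger. Put $y=X_a-X_b$ and $\xi=V_a-V_b$. On $\{|y|<1/2\}$ the change of variables $\mathbf Z\mapsto(\mathbf Z',y,\xi)$ is one-to-one and has unit Jacobian. After the merger, the trajectory depends on $\mathbf Z'$ only. We split $I(\cP,s)$ according to the first merger.

\emph{There is no merger in $[s,t]$.} The flow is then injective with Jacobian $J(s,t)$. These states contribute at most $\int\Phi_\cP$.

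\emph{The pair $\{a,b\}$ merges first, at time $s$.} Then $|y|\le\ell_{ab}$. By \eqref{eq:merge}, the merger puts a factor at most $e^{-\beta|\xi|^2/2}$ in $J$. Integrating $y$ and $\xi$, we bound the contribution by $C\ell_{ab}^3I(\cP_{ab},s)$.

\emph{The pair $\{a,b\}$ merges first, at a time $\tau\in(s,t]$.} At that time $y=\ell_{ab}n$ with $n\in\mathbb S^2$. The state at time $s$ is recovered from $(\tau,n,\xi,\mathbf Z')$ by running \eqref{eq:newton} backward. This parametrization is smooth and one-to-one on the set considered. As in the special flow representation of hard spheres \cite{CIP}, its Jacobian is the flux through $\{|y|=\ell_{ab}\}$ times the Jacobian of the backward flow:
\[
\dd\mathbf Z=e^{\int_s^\tau\cT}\,\ell_{ab}^2\,|\xi\cdot n|\dd\tau\dd n\dd\xi\dd\mathbf Z' .
\]
The area formula covers grazing contacts as well. The exponential cancels the corresponding factor in $J$. Integrating $n$ and $\xi$, we bound the contribution by $C\ell_{ab}^2\int_s^tI(\cP_{ab},\tau)\dd\tau$.

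Altogether,
\[
I(\cP,s)\le A^{N-\#\cP}M+C\sum_{\{a,b\}}\Big(\ell_{ab}^3\,I(\cP_{ab},s)+\ell_{ab}^2\int_s^tI(\cP_{ab},\tau)\dd\tau\Big).
\]
By induction on $\#\cP$, the function $I^*(s)=\max_\cP A^{\#\cP-N}I(\cP,s)$ is bounded. Moreover $\ell_{ab}\le4r(m_a+m_b)^{1/3}$ and $\sum_{\{a,b\}}(m_a+m_b)\le N^2$. Hence
\[
I^*(s)\le M+CAN^2r^3I^*(s)+CAN^2r^2\int_s^tI^*(\tau)\dd\tau .
\]
We absorb the second term on the right and apply Gronwall's lemma.
\end{proof}

\section{Main estimate for a given configuration}\label{sec:estimate}

\subsection{Main result of this section}
Fix $t\in[0,T]$ and a configuration $(\cP,\mathbf Z)$. Let $S$ be the set of singletons of $\cP$ and $n=\#S$. We apply the definitions of Section~\ref{sec:random} to the points $(Z_i)_{i\in S}$, listed by increasing index, and to
\[
\cO=\bigcup_{m_a\ge2}\overline B(X_a,2r_a+d).
\]
This set satisfies $|\cO|\lesssim\sum_a(r_a^3+d^3)\lesssim\eps$. Let $I\subset S$ be the set of isolated droplets, and let
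\[
\cK=\sum_{a\in\cP\setminus I}m_a\la V_a\ra^2,\qquad W_a=V_a-u(X_a).
\]
We use the functional $\cD$ for the two functions
\[
\psi=\nabla_v\log f,\qquad h_*=v-u-(\gamma^{-1}-\nu)\frac{\Delta u}{\rho}.
\]
Both are $\lesssim\la v\ra$ in modulus. By \eqref{eq:weak} and $\gamma=6\pi Nr$,
\begin{equation}\label{eq:means}
j_\psi=0,\qquad N\int_\T j_{h_*}\cdot\phi=(u,\phi)\quad\text{for all }\phi\in\cH .
\end{equation}
Finally, we set
\[
\cQ=\cD[\psi]+\cD[h_*]+\cK+N\sigma .
\]
These quantities make sense whether or not the configuration is admissible.

\begin{proposition}\label{prop:main}
Assume that the configuration is admissible and that $\cE\lesssim N$. Then $\cQ\lesssim N$, and
\begin{align}
\cT-3n&\lesssim\cQ,\label{eq:P1}\\
\sum_{i\in S}|F_i-W_i|^2+r^{-1}\|U-u\|_{L^2}^2&\lesssim\cQ,\label{eq:P2}\\
\Big|\sum_{i\in S}\psi(Z_i)\cdot(F_i-W_i)-2\beta\sum_{m_a\ge2}V_a\cdot F_a\Big|&\lesssim\cQ .\label{eq:P3}
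\end{align}
\end{proposition}

The bound \eqref{eq:P3} is the essential one. Applying the Cauchy--Schwarz inequality to \eqref{eq:P2} would give only $(N\cQ)^{1/2}$, which is too weak for a Gronwall argument. The gain comes from $j_\psi=0$.

The proof uses the following local fields, which are constructed in Appendix~\ref{app:corr}. Correctors of this kind go back to \cite{Allaire}, and (i) is a version of the averaged Stokes law in \cite[Lemma~5.1]{HS1}.

\begin{lemma}\label{lem:corr}
\begin{enumerate}[label={\normalfont(\roman*)},leftmargin=*]
\item For $X\in\T$ there is a linear map $\R^3\ni k\mapsto w[k]\in\cH$ such that $w[k]$ equals $k$ in $B(X,r)$, vanishes outside $B(X,d)$, and satisfies
\begin{equation}\label{eq:c1}
|w[k](x)|\lesssim\frac{r|k|}{|x-X|},\qquad\big|(w[k],w[k'])-k\cdot k'\big|\lesssim\eps|k||k'| .
\end{equation}
If $\phi\in\cH$ has zero mean on $\partial B(X,r)$, then
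\begin{equation}\label{eq:c2}
\big|(w[k],\phi)+k\cdot\phi_d(X)\big|\lesssim\eps^{1/2}|k|\,\|\phi\|_{B(X,d)},\qquad|\phi_d(X)|\lesssim\|\phi\|_{B(X,d)} .
\end{equation}
\item For each drop $a$ there is a linear map $k\mapsto w'_a[k]\in\cH$ such that $w'_a[k]$ equals $k$ in $B_a$, vanishes outside $B(X_a,(1+\delta)r_a)$, and satisfies $|w'_a[k]|\lesssim|k|$ and $\|w_a'[k]\|^2\lesssim m_a|k|^2$.
\item In an admissible configuration there is $\tilde u\in\cH$ that equals $u(X_a)$ in each $B_a$ and satisfies $\|\tilde u-u\|^2\lesssim Nr^2$.
\end{enumerate}
\end{lemma}

Let $w_a$ be the field of (i) centered at $X_a$ if $a\in I$, and let $w_a=w_a'$ otherwise. By \eqref{eq:adm} and the definition of $I$, these fields live in disjoint balls. Hence
\[
\mathbf w[\mathbf k]:=\sum_aw_a[k_a]\in\cH[\mathbf k],\qquad\|\mathbf w[\mathbf k]\|^2\lesssim|\mathbf k|_m^2:=\sum_am_a|k_a|^2 .
\]
We decompose the flow as
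\[
U=\tilde u+\mathbf w[\mathbf W]+e .
\]
The remainder $e$ belongs to $\cH[\mathbf 0]$, so that $(U,e)=0$ by \eqref{eq:force}. In the rest of this section the hypotheses of Proposition~\ref{prop:main} are in force.

\subsection{Estimating the remainder $e$}

\begin{lemma}\label{lem:dual}
Let $h\in\{\psi,h_*\}$. Suppose that $k_i=h(Z_i)$ for $i\in S$ and that $|k_a|\lesssim\la V_a\ra$ for all $a$. Then
\[
\Big|(\mathbf w[\mathbf k],e)+n\int_\T j_h\cdot e_d\Big|\lesssim\cQ^{1/2}\|e\| .
\]
\end{lemma}

\begin{proof}
In each $B_i$ the field $e$ is a rotation about $X_i$, so it has zero mean on $\partial B_i$. The balls $B(X_i,d)$ with $\theta_i=1$ are disjoint. The second bound in \eqref{eq:c2} therefore gives $q_n(e)\lesssim\|e\|^2$. By \eqref{eq:defD},
\[
\Big|\sum_{i\in S}\theta_i\,k_i\cdot e_d(X_i)-n\int_\T j_h\cdot e_d\Big|\lesssim\cD[h]^{1/2}\|e\| .
\]
It remains to bound $(\mathbf w[\mathbf k],e)+\sum_{i\in S}\theta_ik_i\cdot e_d(X_i)$. By the first bound in \eqref{eq:c2}, the isolated droplets contribute $O((\eps\cE)^{1/2}\|e\|)$. For the other drops we estimate the two terms separately, using Lemma~\ref{lem:corr}(ii) and $q_n(e)\lesssim\|e\|^2$. They contribute $O(\cK^{1/2}\|e\|)$.
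\end{proof}

\begin{lemma}\label{lem:e}
One has $\|e\|^2\lesssim\cQ$.
\end{lemma}

\begin{proof}
Let $k_i=h_*(Z_i)$ for $i\in S$, and $k_a=W_a$ for the other drops. By \eqref{eq:means}, $n\int j_{h_*}\cdot e_d=\frac nN(u_d,e)$. Since $(U,e)=0$,
\[
\|e\|^2=-\Big[(\mathbf w[\mathbf k],e)+n\int_\T j_{h_*}\cdot e_d\Big]-\Big(\mathbf w[\mathbf W-\mathbf k]+(\tilde u-u)+(u-u_d)+\frac{N-n}Nu_d,\ e\Big).
\]
Lemma~\ref{lem:dual} bounds the bracket. For the other terms we use $u\in C^2$ and $1/r\lesssim N$, which give
\begin{gather*}
\|\mathbf w[\mathbf W-\mathbf k]\|^2\lesssim N(\gamma^{-1}-\nu)^2,\qquad
\|\tilde u-u\|^2+\|u-u_d\|^2\lesssim N(r^2+d^2),\\
\Big\|\frac{N-n}Nu_d\Big\|^2\lesssim N-n\le\cK .
\end{gather*}
Each of these is $\lesssim\cQ$, by \eqref{eq:window} and \eqref{eq:scales}.
\end{proof}

\subsection{Estimating the forces}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Completing the squares in \eqref{eq:defD} and using \eqref{eq:means}, we find
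\[
\cD[\psi]\le\sum_{i\in S}|\psi(Z_i)|^2,\qquad\cD[h_*]\le\sum_{i\in S}|h_*(Z_i)|^2+\|u_d\|^2 .
\]
Hence $\cQ\lesssim N$.

By \eqref{eq:var}, $k\cdot\mathcal R_{aa}k\le\|w_a[k]\|^2$. Thus $\cT\le3(1+C\eps)\#I+C\cK$, which proves \eqref{eq:P1}.

For any $\mathbf k$, formula \eqref{eq:force} gives
\[
\sum_ak_a\cdot F_a=(\mathbf w[\mathbf k],e)+(\mathbf w[\mathbf k],\mathbf w[\mathbf W])+(\mathbf w[\mathbf k],\tilde u-u)-\frac1{6\pi r}\int_\T\mathbf w[\mathbf k]\cdot\Delta u .
\]
Lemma~\ref{lem:corr} implies $\int|w_a[k]|\lesssim m_ard^2|k|$ for every $a$. The last two terms are therefore $O((r+d^2)N^{1/2}|\mathbf k|_m)$. The second term is a sum over the drops, and we apply \eqref{eq:c1} to the isolated ones. This yields
\begin{equation}\label{eq:repr}
\Big|\sum_ak_a\cdot F_a-\sum_{i\in S}k_i\cdot W_i-(\mathbf w[\mathbf k],e)\Big|\lesssim\eps N^{1/2}|\mathbf k|_m+\sum_{a\notin I}m_a|k_a|\la V_a\ra .
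\end{equation}

First take $k_i=F_i-W_i$ for $i\in S$, and $k_a=0$ otherwise. Then \eqref{eq:repr} and Lemma~\ref{lem:e} give
\[
\sum_{i\in S}|F_i-W_i|^2\lesssim\|e\|^2+N\eps^2+\cK\lesssim\cQ .
\]
By \eqref{eq:sob} and the pointwise bounds of Lemma~\ref{lem:corr}, we also have
\[
\|U-u\|_{L^2}^2\lesssim r\|e\|^2+r\|\tilde u-u\|^2+r^2d\,\cE\lesssim r\cQ .
\]
This proves \eqref{eq:P2}.

Next take $k_i=\psi(Z_i)$ for $i\in S$, and $k_a=-2\beta V_a$ otherwise. The right-hand side of \eqref{eq:repr} is then $\lesssim N\eps+\cK$. Since $j_\psi=0$, Lemmas~\ref{lem:dual} and~\ref{lem:e} give $|(\mathbf w[\mathbf k],e)|\lesssim\cQ$. This proves \eqref{eq:P3}.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We compare the cloud with the reference weight
\[
\Pi_\cP(t,\mathbf Z)=\prod_{i\in S}f(t,Z_i)\prod_{m_a\ge2}C_1^{m_a}e^{-\beta m_a|V_a|^2}.
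\]
Along a trajectory, define
\[
\Lambda(t)=\log\frac{f_0^N(\mathbf Z^0)}{J(0,t)\,\Pi_{\cP(t)}(t,\mathbf Z(t))} .
\]
In the absence of mergers, $\Lambda(t)$ is the logarithm of the ratio between the $N$-particle density and $f(t)^{\otimes N}$.

\medskip
\emph{Step 1: growth of $\Lambda$.}
The Gaussian bound on $f_0$ and Markov's inequality provide a constant $C_2$ such that the event
\[
\mathcal A_1=\Big\{\sum_i\la V_i^0\ra^2\le C_2N\Big\}
\]
has probability at least $1-e^{-N}$. On this event $\cE(t)\lesssim N$ by \eqref{eq:energy}, so Proposition~\ref{prop:main} applies at all times.

Before the mergers at time $0$, the ratio in the definition of $\Lambda$ is $f_0^N/f_0^{\otimes N}\le e^{N\sigma}$. At a merger the product $J\Pi$ does not decrease, by \eqref{eq:merge} and the bound $f\le C_1e^{-\beta|v|^2}$. Hence $\Lambda$ can only jump down. Between mergers, \eqref{eq:limit} and \eqref{eq:newton} give
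\[
\frac{\mathrm d}{\mathrm dt}\log f(t,Z_i)=3+\psi(Z_i)\cdot(W_i-F_i),\qquad i\in S .
\]
Consequently,
\[
\dot\Lambda=\cT-3n+\sum_{i\in S}\psi(Z_i)\cdot(F_i-W_i)+2\beta\sum_{m_a\ge2}V_a\cdot(m_ag-F_a).
\]
The gravity term is $O(\cK)$. With \eqref{eq:P1} and \eqref{eq:P3} we get $\dot\Lambda\le C\cQ$. On $\mathcal A_1$ we therefore have
\begin{equation}\label{eq:LY}
\Lambda(t)\le CY(t),\qquad\text{where}\quad Y(t):=N\sigma+\int_0^t\cQ(s)\dd s .
\end{equation}

\emph{Step 2: an exponential bound.}
Let $\Gamma>0$ satisfy
\begin{equation}\label{eq:Gamma}
(r\Gamma)^3\le\sigma .
\end{equation}
Its value is chosen in Step 3, and no constant below depends on it. Let $\eta=\frac13\min(\eta_0,\beta/2)$, where $\eta_0$ is given by Proposition~\ref{prop:fluct} for both $\psi$ and $h_*$. Put
\[
\Theta=\eta\big(\min(\cD[\psi],\Gamma)+\min(\cD[h_*],\Gamma)+\cK\big).
\]

Fix $t$ and $\cP$. We integrate $e^\Theta\Pi_\cP$ first over the singletons, with the other drops frozen. The set $\cO$ is then deterministic, and the singletons are independent with law $f(t)$. Thus H\"older's inequality, Lemma~\ref{lem:crowded} and Proposition~\ref{prop:fluct} apply. Integrating next over the other drops, we obtain
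\[
\int e^\Theta\,\Pi_\cP\dd\mathbf Z\le e^{CN\sigma}\prod_{m_a\ge2}C_1^{m_a}\int_{\R^3}e^{-\beta m_a|v|^2+\eta m_a\la v\ra^2}\dd v\le e^{CN\sigma}A^{N-\#\cP}
\]
for some constant $A$. The last inequality uses $\sum_{m_a\ge2}m_a\le2(N-\#\cP)$.

By the definition of $\Lambda$, Lemma~\ref{lem:liouville} and $Nr^2\lesssim\sigma$, there is a constant $C_3$ such that, for all $t\le T$,
\[
\E\,e^{\Theta(t)-\Lambda(t)}\le\int J(0,t)\,\big(e^\Theta\Pi_{\cP(t)}\big)(t,\mathbf Z(t))\dd\mathbf Z^0\le e^{C_3N\sigma}.
\]
Hence the event
\[
\mathcal A_2=\Big\{e^{\Theta(T)-\Lambda(T)}+\int_0^Te^{\Theta(t)-\Lambda(t)}\dd t\le e^{(C_3+1)N\sigma}\Big\}
\]
has probability at least $1-(1+T)e^{-N\sigma}$.

\medskip
\emph{Step 3: the Gronwall argument.}
We work on $\mathcal A_1\cap\mathcal A_2$. Let $\mathcal B$ be the set of times at which $\Theta>\Lambda+(C_3+2)N\sigma$. Then $|\mathcal B|\le e^{-N\sigma}$ and $T\notin\mathcal B$. Since $\cQ\lesssim N$ and $N\sigma\gtrsim N^{1/2}$, for large $N$ we have
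\[
\int_{\mathcal B}\cQ\dd t\le N\sigma .
\]
By \eqref{eq:LY}, there is a constant $C_4$ such that
\begin{equation}\label{eq:TY}
\Theta(t)\le C_4Y(t)\qquad\text{for }t\notin\mathcal B .
\end{equation}
We now choose
\[
C_5=1+C_4/\eta,\qquad L=3C_4e^{C_5T}/\eta,\qquad\Gamma=LN\sigma .
\]
Then $(r\Gamma)^3\le L^3\gamma^3\sigma^3\le L^3c^2\sigma$ by \eqref{eq:window}. So \eqref{eq:Gamma} holds if $c\le L^{-3/2}$.

Suppose that $C_4Y<\eta\Gamma$ on $[0,t_1)$. At the times of this interval outside $\mathcal B$, \eqref{eq:TY} shows that neither truncation in $\Theta$ is active. At those times $\cQ=\Theta/\eta+N\sigma\le C_5Y$. It follows that, for $t\le t_1$,
\[
Y(t)\le2N\sigma+C_5\int_0^tY(s)\dd s,\qquad\text{hence}\qquad Y(t)\le2N\sigma e^{C_5T}.
\]
In particular $C_4Y(t_1)\le\frac23\eta\Gamma$. Since $Y$ is continuous and $C_4Y(0)<\eta\Gamma$, we can take $t_1=T$. We have proved that
\begin{equation}\label{eq:final}
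\int_0^T\cQ\dd t\lesssim N\sigma,\qquad\cK(T)\le\Theta(T)/\eta\lesssim N\sigma .
\end{equation}

\emph{Step 4: conclusion.}
We have $N-\#S_T\le\cK(T)\lesssim N\sigma$. For $i\in S_T$, equation \eqref{eq:newton} reads
\[
\dot V_i=g+u(t,X_i)-V_i-(F_i-W_i).
\]
As $u$ is Lipschitz in $x$, this gives $\sup_{t\le T}|Z_i-\bar Z_i|^2\lesssim\int_0^T|F_i-W_i|^2\dd t$. Both estimates in \eqref{eq:main} now follow from \eqref{eq:P2} and \eqref{eq:final}.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
Take $\sigma=(Nr^3)^{1/4}+(\gamma^{-1}-\nu)^2$. In case (ii), $\sigma\to0$ and $\gamma$ is bounded. In case (i),
\[
\sigma\gamma^{3/2}=(6\pi)^{3/2}(N^{7/9}r)^{9/4}+\gamma^{-1/2}\longrightarrow0 .
\]
In both cases \eqref{eq:window} holds for large $N$, and $\gamma\sigma\to0$. Theorem~\ref{thm:main} gives the convergence of $U$.

The characteristic flow of \eqref{eq:limit} is Lipschitz and transports $f_0$ to $f(t)$. On the event \eqref{eq:main} we therefore have
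\[
\sup_{t\le T}\|\mu_t^N-f(t)\|_{[C_b^{0,1}]^*}\lesssim\sigma^{1/2}+W_1\Big(\frac1N\sum_i\delta_{Z_i^0},\,f_0\Big),
\]
where $W_1$ is the Wasserstein distance. For $N$ independent samples of a law on $\R^6$ with finite moments of all orders, the expectation of the last term is $O(N^{-1/6})$ by \cite[Theorem~1]{FG}. The complementary event contributes at most $Ce^{-N\sigma}\lesssim\sigma^{1/2}$.\qed

\appendix

\section{Construction of the correctors}\label{app:corr}

We prove Lemma~\ref{lem:corr}. Each field below is the curl of a potential supported in a small ball, so it is divergence-free and has zero mean.

\medskip
(i) Take $X=0$ and write $s=|x|$. For $s\le r$ let $\lambda=1/2$ and $\varpi=0$. For $s>r$ let
\[
\lambda(s)=\frac{3r}{4s}-\frac{r^3}{4s^3},\qquad\varpi(x)=\frac{3r}2\,\frac{k\cdot x}{s^3}.
\]
The field $G=\curl(\lambda\,k\times x)$ equals $k$ in $B(0,r)$. Outside this ball, $(G,\varpi)$ is the classical Stokes flow around a sphere moving with velocity $k$. Its traction on the sphere is the constant vector $-3k/(2r)$. Hence
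\[
-\Delta G+\nabla\varpi=6\pi r\,k\,\varsigma\qquad\text{in }\R^3,
\]
where $\varsigma$ is the uniform probability measure on $\partial B(0,r)$.

Let $\chi$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
\[
w[k]=\curl\big(\chi(s/d)\,\lambda(s)\,k\times x\big).
\]
The pointwise bound in \eqref{eq:c1} is immediate. Moreover,
\[
-\Delta w[k]+\nabla\big(\chi(s/d)\varpi\big)=6\pi r\,\big(k\varsigma-b[k]\big),
\]
where $b[k]$ is supported in $\{d/2\le s\le d\}$ and $|b[k]|\lesssim|k|d^{-3}$. The left-hand side has zero integral, so $\int b[k]=k$. Testing with $\phi\in\cH$ gives
\[
(w[k],\phi)=k\cdot\fint_{\partial B(0,r)}\phi-\int b[k]\cdot\phi .
\]
The choice $\phi=w[k']$ proves the second bound in \eqref{eq:c1}.

If $\phi$ has zero mean on $\partial B(0,r)$, Poincar\'e's inequality gives
\[
\big|(w[k],\phi)+k\cdot\phi_d(0)\big|=\Big|\int b[k]\cdot\big(\phi-\phi_d(0)\big)\Big|\lesssim|k|\,d^{-1/2}\|\nabla\phi\|_{L^2(B(0,d))} .
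\]
This is the first bound in \eqref{eq:c2}. The second one follows from it, because $|(w[k],\phi)|\lesssim|k|\,\|\phi\|_{B(0,d)}$.

\medskip
(ii) Let $\chi_\delta$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[1+\delta,\infty)$. With $y=x-X_a$, set
\[
w_a'[k]=\curl\big(\tfrac12\chi_\delta(|y|/r_a)\,k\times y\big).
\]
By scaling, $|w'_a[k]|\lesssim|k|$ and $\|w_a'[k]\|^2\lesssim(r_a/r)|k|^2\le m_a|k|^2$.

\medskip
(iii) Since $\dv u=0$, the potential
\[
A_a(y)=\int_0^1\tau\,\big(u(X_a+\tau y)-u(X_a)\big)\times y\dd\tau
\]
satisfies $\curl A_a=u-u(X_a)$. As $u\in C^2$, we have $|\nabla^lA_a|\lesssim|y|^{2-l}$ for $l=0,1,2$ and $|y|\le1$. Set
\[
\tilde u=u-\sum_a\curl\big(\chi_\delta(|y|/r_a)A_a\big).
\]
The corrections have bounded gradients, and their supports are disjoint by \eqref{eq:adm}. Hence $\|\tilde u-u\|^2\lesssim r^{-1}\sum_ar_a^3=Nr^2$.\qed

\section{Analysis of the limit system}\label{app:limit}

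We prove Proposition~\ref{prop:limit}. We use the norms
\[
\|f\|_{X^s}^2=\sum_{|\alpha|\le s}\int\la v\ra^6|\partial^\alpha_{x,v}f|^2\dd x\dd v .
\]
They satisfy $\|\rho\|_{H^s}+\|j\|_{H^s}\le C\|f\|_{X^s}$.

\medskip
\emph{The kinetic equation.}
Let $u\in L^\infty(0,T;H^4)\cap C([0,T];L^2)$ be given. By interpolation, $u\in C([0,T];C^2)$. The characteristic flow $\bar Z$ and its inverse are Lipschitz, and
\[
f(t,\bar Z(t,z))=e^{3t}f_0(z),\qquad|\bar V(t,z)-e^{-t}v|\le t\,(|g|+\|u\|_{L^\infty}).
\]
Together with Assumption~\ref{ass}, this gives \eqref{eq:bounds}. If $T\le1$ and $T\|u\|_{L^\infty}\le1$, the lower bound on $\rho$ depends only on $f_0$ and $g$.

Differentiating the equation yields
\begin{equation}\label{eq:X4}
\frac{\mathrm d}{\mathrm dt}\|f\|_{X^4}\le C(1+\|u\|_{H^4})\|f\|_{X^4}.
\end{equation}
The only terms that need attention are $\partial^{\alpha'}u\cdot\nabla_v\partial^{\alpha-\alpha'}f$ with $\alpha'\ne0$. If $|\alpha'|\le2$, the first factor is bounded. If $|\alpha'|\ge3$, the second factor belongs to $H^2_x(L^2_v)\subset L^\infty_x(L^2_v)$, with the weight $\la v\ra^3$. For two fields $u$ and $u'$ one obtains in the same way
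\begin{equation}\label{eq:X0}
\frac{\mathrm d}{\mathrm dt}\|f-f'\|_{X^0}\le C(1+\|u\|_{L^\infty})\|f-f'\|_{X^0}+C\|f'\|_{X^4}\|u-u'\|_{L^2}.
\end{equation}

\emph{The fluid equation.}
Let $\rho,j\in H^4$ with $\rho\ge\rho_->0$. The Lax--Milgram lemma solves \eqref{eq:weak} in $\cH$ if $\nu>0$, and in the $L^2$ closure of $\cH$ if $\nu=0$. These spaces are invariant under translations. By the method of difference quotients, for $1\le|\alpha|\le4$,
\[
\rho_-\|\partial^\alpha u\|_{L^2}\le\|\partial^\alpha j\|_{L^2}+\|[\partial^\alpha,\rho]u\|_{L^2}\le\|j\|_{H^4}+C\|\rho\|_{H^4}\|u\|_{H^{|\alpha|-1}} .
\]
Also $\rho_-\|u\|_{L^2}\le\|j\|_{L^2}$. By induction, $\|u\|_{H^4}$ is bounded in terms of $\rho_-$ and $\|f\|_{X^4}$. Two solutions satisfy
\begin{equation}\label{eq:uL2}
\rho_-\|u-u'\|_{L^2}\le\|j-j'\|_{L^2}+\|u'\|_{L^\infty}\|\rho-\rho'\|_{L^2}.
\end{equation}

\emph{Local existence and uniqueness.}
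Consider the map that sends $u$ to $f$, and then $f$ to a new fluid velocity. By \eqref{eq:X4} and the preceding bounds, for small $T$ it preserves a sufficiently large ball of $L^\infty(0,T;H^4)$. By \eqref{eq:X0} and \eqref{eq:uL2}, it is a contraction on this ball for the norm of $C([0,T];L^2)$. This gives a unique maximal solution. If $T_*<\infty$, then $\|u\|_{H^4}$ is unbounded on $[0,T_*)$. Otherwise $\|f\|_{X^4}$ would stay bounded and $f$ would stay bounded below on compact sets, so the construction could be continued.

\medskip
\emph{Global existence for $\nu>0$.}
Suppose that $T_*<\infty$. All the following bounds are uniform on $[0,T_*)$. Let $M_k=\int\la v\ra^kf$. Taking $\phi=u$ in \eqref{eq:weak} gives
\[
\nu\|\nabla u\|_{L^2}^2=\int(v-u)\cdot u\,f\le\tfrac14M_2,\qquad\dot M_2\le2|g|M_2 .
\]
Hence $u$ is bounded in $L^6$. Since $f$ is bounded, splitting the velocity integral at a suitable radius gives, for $0\le l\le k$,
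\[
\Big\|\int\la v\ra^lf\dd v\Big\|_{L^{(k+3)/(l+3)}}\le CM_k^{(l+3)/(k+3)},\qquad\text{and thus}\qquad\dot M_k\le C(1+\|u\|_{L^{k+3}})M_k .
\]
With $k=3$ we find that $j-\rho u$ is bounded in $L^{3/2}$. By Stokes regularity, $u$ is bounded in $W^{2,3/2}$, hence in every $L^q$ with $q<\infty$. Then all the moments are bounded, and $u$ is bounded in every $W^{2,q}$, hence in $C^1$.

The formula for $f$ along characteristics now bounds $j-\rho u$ in $C^1$, so that $u$ is bounded in $C^2$. The same formula then bounds $j-\rho u$ in $C^2$, so that $u$ is bounded in $H^4$. This is a contradiction.\qed

\begin{thebibliography}{99}

\bibitem{Allaire} G.~Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I, II, \emph{Arch. Rational Mech. Anal.} 113 (1991), 209--259 and 261--298.

\bibitem{AW} K.~S. Azoury and M.~K. Warmuth, Relative loss bounds for on-line density estimation with the exponential family of distributions, \emph{Machine Learning} 43 (2001), 211--246.

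\bibitem{CH} K.~Carrapatoso and M.~Hillairet, On the derivation of a Stokes--Brinkman problem from Stokes equations around a random array of moving spheres, arXiv:1804.10498.

\bibitem{CIP} C.~Cercignani, R.~Illner and M.~Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{DGR} L.~Desvillettes, F.~Golse and V.~Ricci, The mean-field limit for solid particles in a Navier--Stokes flow, \emph{J. Stat. Phys.} 131 (2008), 941--967.

\bibitem{FLR} F.~Flandoli, M.~Leocata and C.~Ricci, The Navier--Stokes--Vlasov--Fokker--Planck system as a scaling limit of particles in a fluid, \emph{J. Math. Fluid Mech.} 23 (2021).

\bibitem{FG} N.~Fournier and A.~Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab. Theory Related Fields} 162 (2015), 707--738.

\bibitem{Giunti} A.~Giunti, Derivation of Darcy's law in randomly punctured domains, arXiv:2101.01046.

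\bibitem{GOPR} L.~Gouden\`ege, C.~Olivera, G.~Planas and A.~Richard, Quantitative approximation of the Vlasov(--Fokker--Planck)--Navier--Stokes system by stochastic particle systems, arXiv:2604.18871.

\bibitem{Hil} M.~Hillairet, On the homogenization of the Stokes problem in a perforated domain, \emph{Arch. Ration. Mech. Anal.} 230 (2018), 1179--1228.

\bibitem{Hofer} R.~M. H\"ofer, Sedimentation of inertialess particles in Stokes flows, \emph{Comm. Math. Phys.} 360 (2018), 55--101.

\bibitem{HMS} R.~M. H\"ofer, A.~Mecherbet and R.~Schubert, Derivation of the monokinetic Vlasov--Stokes equations, arXiv:2511.14612.

\bibitem{HS1} R.~M. H\"ofer and R.~Schubert, Sedimentation of particles with very small inertia I: Convergence to the transport-Stokes equation, arXiv:2302.04637.

\bibitem{HS2} R.~M. H\"ofer and R.~Schubert, Sedimentation of particles with very small inertia II: Derivation, Cauchy problem and hydrodynamic limit of the Vlasov--Stokes equation, arXiv:2311.01891.

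\bibitem{JO} P.-E. Jabin and F.~Otto, Identification of the dilute regime in particle sedimentation, \emph{Comm. Math. Phys.} 250 (2004), 415--432.

\bibitem{JW} P.-E. Jabin and Z.~Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces, \emph{J. Funct. Anal.} 271 (2016), 3588--3627.

\bibitem{Koch} D.~L. Koch, Kinetic theory for a monodisperse gas--solid suspension, \emph{Phys. Fluids A} 2 (1990), 1711--1723.

\bibitem{Mecherbet} A.~Mecherbet, Sedimentation of particles in Stokes flow, \emph{Kinet. Relat. Models} 12 (2019), 995--1044.

\bibitem{ORourke} P.~J. O'Rourke, \emph{Collective Drop Effects on Vaporizing Liquid Sprays}, Ph.D. thesis, Princeton University, 1981.

\bibitem{Williams} F.~A. Williams, \emph{Combustion Theory}, 2nd ed., Benjamin/Cummings, 1985.

\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991), 63--80.

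\end{thebibliography}

\end{document}
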